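\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\qb}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sS}{\mathsf{S}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
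\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}

\title{The cohomology of $\Mb_{g,n}$ in the full Chenevier--Lannes range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for all $g$ and $n$ and all $k\leq 22$, the semisimplified $\ell$-adic cohomology $H^k(\Mb_{g,n})$ is a sum of Tate twists of the eleven Galois representations on the list of Chenevier and Lannes. This is the whole range of their classification; Canning, Larson, and Payne treated $k\leq 15$. The main new step is in genus $3$. An excess intersection calculation transfers the pure cohomology of the moduli space of plane quartics with at most $19$ marked points to a moduli space of pointed quartic surfaces, where it is controlled by a Shimura variety for $\SO(19,2)$.
\end{abstract}

\maketitle

\section{Introduction}

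Chenevier and Lannes showed that the groups $\PGL_m$ over $\qq$ have exactly eleven algebraic cuspidal automorphic representations of level one and motivic weight at most $22$ \cite[Theorem F]{CL}. Since $\Mb_{g,n}$ has good reduction at every prime, the Langlands conjectures predict that these account for all of its cohomology in degrees at most $22$; see \cite[Section 3]{BF}. Building on \cite{AC,BFP,CLP11}, Canning, Larson, and Payne verified this through degree $15$ \cite[Theorem 1.1]{CLP}. Later work has studied degree $15$ more closely \cite{BIKL} and described the holomorphic forms through degree $18$ \cite{CLPW}; see \cite{Payne} for a survey. Here we prove the prediction in full.

All cohomology has coefficients in $\qb_\ell$. Put $\sL=H^2(\pp^1)$. Write $\sS_w$ for the Galois representation attached to the level one elliptic cusp form of weight $w$, and $\sS_{a,b}$ for the one attached to the genus $2$ Siegel cusp form of weight $\Sym^a\otimes\det^b$. The list of Chenevier and Lannes corresponds to
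\begin{equation}\label{list}
\mathbf 1,\ \ \sS_{12},\ \ \sS_{16},\ \ \sS_{18},\ \ \sS_{20},\ \ \sS_{6,8},\ \ \sS_{22},\ \ \sS_{4,10},\ \ \sS_{8,8},\ \ \sS_{12,6},\ \ \Sym^2\sS_{12}.
\end{equation}

\begin{thm}\label{main}
Let $k\leq 22$. For all $g$, $n$, and $\ell$, the semisimplification of $H^k(\Mb_{g,n})$ is a direct sum of representations $\sL^j\otimes\mathsf M$, with $j\geq 0$ and $\mathsf M$ in the list \eqref{list}.
\end{thm}

\noindent Thus only $\sL^{k/2}$ occurs for even $k\leq 20$. The possible summands in the other degrees above $15$ are as follows.
\[
\begin{array}{c|l}
17&\sL^3\sS_{12},\ \sL\sS_{16},\ \sS_{18}\\
19&\sL^4\sS_{12},\ \sL^2\sS_{16},\ \sL\sS_{18},\ \sS_{20},\ \sS_{6,8}\\
21&\sL^5\sS_{12},\ \sL^3\sS_{16},\ \sL^2\sS_{18},\ \sL\sS_{20},\ \sL\sS_{6,8},\ \sS_{22},\ \sS_{4,10},\ \sS_{8,8},\ \sS_{12,6}\\
22&\sL^{11},\ \Sym^2\sS_{12}
\end{array}
\]
Unlike \cite[Theorem 1.1]{CLP}, our theorem makes no claim about isomorphism classes of rational Hodge structures. It does restrict the Hodge numbers, by the Hodge--Tate decomposition. For instance, $h^{10,11}$ and $h^{9,12}$ always vanish, and $h^{p,22-p}=0$ unless $p$ is $0$, $11$, or $22$. It also removes the conjectural input from the calculation of $H^*(\Mb_{3,n})$ for $n\leq 14$ in \cite{BF}. With Poincar\'e duality, it gives the following.

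\begin{cor}
If $3g-3+n\leq 22$, then the Hasse--Weil zeta function of $\Mb_{g,n}$ is an alternating product of shifts of the automorphic $L$-functions attached to \eqref{list}. In particular, it has meromorphic continuation to the complex plane.
\end{cor}

As in \cite{AC,CLP}, induction over the boundary reduces Theorem~\ref{main} to a statement about the pure cohomology of finitely many spaces $\M_{g,n}$. The base cases of genus at least $3$ in \cite{CLP} have algebraic pure cohomology. In our range this is far from true. For example, $\Mb_{3,15}$ has a holomorphic $21$-form that comes from a Teichm\"uller modular form of odd weight, and not from a Siegel modular form \cite{CFvdG}. We do not compute such base cases. We prove that they are automorphic, with no control of the level, and then apply the theorem of Chenevier and Lannes itself. The following notion is adapted to this strategy.

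For a regular algebraic polarizable cuspidal automorphic representation $\pi$ of some $\GL_m$ over $\qq$, and an isomorphism $\iota\colon\qb_\ell\cong\mathbb C$, let $r_\iota(\pi)$ be the associated Galois representation \cite[Theorem 2.1.1]{BLGGT}. Let $P_k(X)=W_{-k}H_k^{BM}(X)$ be the lowest weight part of Borel--Moore homology. If $X$ is smooth of dimension $d$, this is a Tate twist of $W_{2d-k}H^{2d-k}(X)$.

\begin{definition}
An $\ell$-adic homology or cohomology group is \emph{admissible} if there is a finite set $\Pi$ of such representations $\pi$ with the following property. For all $\ell$ and $\iota$, on a sufficiently small open subgroup of $\Gal(\qb/\qq)$, each irreducible constituent is a constituent of a Tate twist of $r_\iota(\pi)$ for some $\pi\in\Pi$. It is \emph{Tate} if one can take $\Pi=\{\mathbf 1\}$. A space $X$ over $\qb$ is admissible, or Tate, if every $P_k(X)$ is.
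\end{definition}

\begin{thm}\label{g3}
The nonhyperelliptic locus in $\M_{3,n}$ is admissible for $n\leq 19$.
\end{thm}

\noindent The quartic surfaces with a given smooth plane section, other than cones, form a weighted projective space of dimension $16$. Coplanarity imposes $n-3$ conditions on $n$ points of a surface. When $n-3\leq 16$, the self-intersection formula then shows that the pure cohomology of the space of pointed quartic curves is a summand of that of a space of pointed quartic surfaces.

\begin{thm}\label{g4}
The moduli space $\M_{4,n}$ is admissible for $n\leq 13$.
\end{thm}

\noindent For $13$ points, the proof passes through $3$-torsion on Jacobians of genus $2$ curves to triple covers of genus at most $1$. In higher genus, we use the hard Lefschetz theorem to show that the relevant homology is supported on loci of special curves. We treat those loci by studying when marked points impose independent conditions on linear systems, as Canning and Larson do in \cite{CaLa}.

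We use two deep results on Shimura varieties, due to Canning--Petersen--Ta\"ibi and to Zhu, which are stated in Theorem~\ref{inputs}. Both rest on Arthur's endoscopic classification \cite{Arthur}, and hence so does Theorem~\ref{main}. The statements left open in \cite{Arthur} are proved in the preprints \cite{AGIKMS,HD}.

\section{Preliminaries}

In this section, we collect the formal properties of admissible spaces and the automorphic results that we need. We then explain why admissibility is enough for Theorem~\ref{main}.

\subsection{Pure homology}
By a \emph{space} we mean the quotient stack of a variety over $\qb$ by a linear algebraic group. Its Borel--Moore homology is defined by finite-dimensional approximation, as in \cite{EG}. All stratifications are finite. Since $H_k^{BM}$ has weights at least $-k$, a closed subspace $Z\subset X$ gives an exact sequence
\begin{equation}\label{excision}
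P_k(Z)\to P_k(X)\to P_k(X\smallsetminus Z)\to 0.
\end{equation}
The next lemma parallels \cite[Proposition 4.2]{CLP}. We will usually use it without comment.

\begin{lem}\label{formal}
The following statements hold, and remain true with ``Tate'' in place of ``admissible.''
\begin{enumerate}
\item An open subspace of an admissible space is admissible. A space stratified by admissible spaces is admissible.
\item If $Y\to X$ is proper and surjective and $Y$ is admissible, then so is $X$.
\item If $X$ is admissible, then so is any affine, projective, or flag bundle over $X$, and so is the product of $X$ with a Tate space.
\item Let $X\to Y$ be a torsor under a linear algebraic group $G$. If $X$ is admissible, then so is $Y$. The converse holds if $G$ is connected.
\item Let $X\to T$ be equivariant for a connected linear algebraic group with finitely many orbits on $T$. If all fibers are admissible, then so is $X$.
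\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \eqref{excision}. Proper surjections induce surjections on $P_k$ \cite[Section 7]{Jannsen}, which gives (2). Part (3) follows from the Leray--Hirsch and K\"unneth theorems. Using a Borel subgroup and a maximal torus, (2) and (3) reduce (4) to the case $G=\mathbb G_m$. There, \eqref{excision} for the zero section of the associated line bundle reads
\[
P_k(Y)\to P_{k-2}(Y)(1)\to P_k(X)\to 0.
\]
Both implications follow, the first by descending induction on $k$. For (5), the part of $X/G$ over the orbit of $t$ is $X_t/G_t$, so we can apply (1) and (4).
\end{proof}

By (4), we may ignore the scalar automorphisms of line bundles in moduli problems.

For a sheaf $\WW$ that is pointwise pure of weight $w$, let $P_i(X,\WW)$ be the dual of $\mathrm{gr}^W_{i+w}H^i_c(X,\WW)$. The sequence \eqref{excision} holds with these coefficients. The standard upper bounds on weights \cite{BBD} give two more facts. First, an inclusion $\WW'\subset\WW$ induces a surjection $P_i(X,\WW)\to P_i(X,\WW')$. Second, if $X$ is smooth with compactification $\overline X$ and $\WW$ is a local system, there is a surjection
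\begin{equation}\label{IH}
IH^i(\overline X,\WW)^\vee\to P_i(X,\WW).
\end{equation}

\subsection{Shimura varieties}
Let $\VV$ be the standard local system of weight one on $\A_g$ or $\M_g$.

\begin{thm}\label{inputs}
The following are admissible.
\begin{enumerate}
\item Fiber powers of the universal elliptic curve over a congruence modular curve, and powers of the Fermat cubic.
\item The groups $IH^i(\A_g^{\mathrm{Sat}},\VV^{\otimes n})$, for $i+n\leq 22$.
\item The intersection cohomology of the Baily--Borel compactification of a Shimura variety for $\SO(V)$, with neat level and with coefficients in any algebraic representation. Here $V$ is a rational quadratic space of signature $(19,2)$ such that $\SO(V)$ is split at all finite places.
\end{enumerate}
\end{thm}

Part (1) is Eichler--Shimura theory \cite{Deligne}, with CM forms accounting for the Fermat cubic. Part (2) is contained in \cite[Theorem 1.4]{CPT}, which lists the constituents. Part (3) is \cite[Theorem 2 and Chapter 9]{Zhu}; the formula for the stable trace formula used there is proved in \cite{Peng}. Zhu expresses the alternating sum of these groups through the Galois representations attached to the cuspidal constituents of finitely many Arthur parameters. Up to twist, these constituents are regular algebraic and polarizable. By purity, there is no cancellation between different degrees.

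We often apply (1) to pairs $(E,N)$, where $E$ is a smooth genus one curve and $N$ is a line bundle of fixed degree $d>0$. Choosing an origin $o$ with $N\cong\cO(do)$ gives a finite cover of their moduli stack by $\M_{1,1}$. So the fiber powers of $E$ over this stack are admissible.

\subsection{Passing to level one}

\begin{prop}\label{levelone}
If $k\leq 22$ and $H_k(\Mb_{g,n})$ is admissible, then Theorem~\ref{main} holds for $H^k(\Mb_{g,n})$.
\end{prop}

\begin{proof}
The dual group $H^k=H^k(\Mb_{g,n})$ is also admissible, say for the set $\Pi$. By \cite[Theorem 1.7]{PT}, for each $\pi\in\Pi$ there are a CM field and a density one set of rational primes such that $r_\iota(\pi)$ is irreducible at each conjugation-invariant place above that set. Let $\ell$ have Frobenius equal to complex conjugation in a Galois CM field containing all of these fields. Such primes have positive density. We can therefore choose $\ell$ so that every $r_\iota(\pi)$ is irreducible, every $\pi\in\Pi$ is unramified at $\ell$, and $H^k$ is crystalline at $\ell$. Moreover, $H^k$ is unramified away from $\ell$ \cite{BE}.

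Let $\rho$ be an irreducible constituent of $H^k$. The component group of the Zariski closure of its image is a finite quotient of $\Gal(\qb/\qq)$. The representations of this quotient lie in the tensor category generated by $\rho$. They are thus crystalline with finite image, and so are unramified at $\ell$ as well as at the other primes. By Minkowski's theorem, the component group is trivial. Hence $\rho$ remains irreducible on every open subgroup.

By admissibility, there are an open normal subgroup $N$ and a Tate twist $r$ of some $r_\iota(\pi)$ such that $\rho|_N$ is a constituent of $r|_N$. By Clifford's theorem, $r|_N$ is a sum of conjugates of $\rho|_N$, all of which are isomorphic to $\rho|_N$. The Hodge--Tate weights of $r$ are distinct, so there is only one summand. Therefore $\rho\cong r\otimes\chi$ for a character $\chi$ of finite order. This character is crystalline, and so is unramified at $\ell$.

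Thus $\pi\otimes\chi$ is unramified at $\ell$. It is unramified at the other primes by local-global compatibility \cite[Theorem 2.1.1]{BLGGT}. After twisting by a power of the norm, it is an algebraic cuspidal representation of $\PGL_m$ of level one. Its motivic weight is the difference between the extreme Hodge--Tate weights of $\rho$, which is at most $k$. By \cite[Theorem F]{CL}, we get $\rho\cong\sL^j\otimes\mathsf M$ with $\mathsf M$ in \eqref{list}. The Hodge--Tate weights show that $j\geq 0$.

This proves the claim for one $\ell$. By purity and the trace formula, the characteristic polynomials of Frobenius on $H^k$ are independent of $\ell$. The same holds for \eqref{list}, so the Chebotarev density theorem gives the claim for every $\ell$.
\end{proof}

\section{Supports for pure homology}

Let $g\geq 2$, let $Z\subset\M_g$ be locally closed, and let $\C^n_Z$ be the $n$-fold fiber power of the universal curve over $Z$. By the relative K\"unneth decomposition, $P_k(\C_Z^n)$ is a sum of Tate twists of groups $P_i(Z,\VV^{\otimes m})$ with $m\leq n$ and $i+m\leq k$. Conversely, $P_i(Z,\VV^{\otimes n})$ is a summand of $P_{i+n}(\C^n_Z)$.

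Say that $Z$ is \emph{$n$-admissible} if its preimage in $\M_{g,m}$ is admissible for all $m\leq n$. Stratifying $\C_Z^m$ by diagonals, we see that $P_i(Z,\VV^{\otimes m})$ is then admissible for all $i$ and all $m\leq n$. The following lemma allows us to replace $\M_g$ by a smaller locus. Compare \cite{Voisin}, where positivity of a cycle class is also used to bound supports.

\begin{lem}\label{lefschetz}
Let $Z\subset\M_g$ be closed, and suppose that $\kappa_1^c$ vanishes in the cohomology of $\M_g\smallsetminus Z$. Then $P_i(Z,\VV^{\otimes n})\to P_i(\M_g,\VV^{\otimes n})$ is surjective for all $n$ and all $i\leq 3g-3-c$.
\end{lem}

\begin{proof}
Put $d=3g-3$. By \eqref{IH} and Poincar\'e duality, $P_i(\M_g,\VV^{\otimes n})$ is a Tate twist of the image of $IH^{2d-i}(\Mb_g,\VV^{\otimes n})$ in $H^{2d-i}(\M_g,\VV^{\otimes n})$. The class $\kappa_1$ is ample on $\Mb_g$. By the hard Lefschetz theorem \cite{BBD}, applied on a finite Galois cover by a projective variety, every class in this image is a multiple of $\kappa_1^{d-i}$. It therefore restricts to zero on $\M_g\smallsetminus Z$. Now apply \eqref{excision}.
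\end{proof}

Let $\M_g^d\subset\M_g$ be the locus of curves of gonality at most $d$.

\begin{lem}\label{supports}
The following vanishing statements hold.
\begin{enumerate}
\item The class $\kappa_1^{g-1}$ vanishes on $\M_g$, and $\kappa_1^{g-2}$ vanishes on $\M_g\smallsetminus\M_g^2$.
\item For $5\leq g\leq 11$, the class $\kappa_1^{g-3}$ vanishes on $\M_g\smallsetminus\M_g^3$.
\item For $g\geq 3$, the class $\kappa_1$ vanishes on the complement of any nonempty divisor in $\M_g$.
\item The class $\kappa_1^5$ vanishes on $\M_{10}\smallsetminus\M_{10}^5$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is due to Looijenga \cite{Looijenga}. For (3), the rational Picard group of $\M_g$ is spanned by $\kappa_1$. A nonzero effective divisor has nonzero class, because the boundary of the Satake compactification has codimension at least two.

In the range of (2), the tautological group $R^{g-3}(\M_g)$ has dimension one and contains $\kappa_1[\M_g^3]$ \cite{Faber}. So it suffices to show that $\kappa_1^2[\M_g^3]\neq 0$. Cut the closure of $\M^3_g$ in $\Mb_g$ by two general divisors in a high multiple of $\kappa_1$ that contain the hyperelliptic locus. This gives an effective cycle having the closure of the hyperelliptic locus as a component. The class $\lambda_g\lambda_{g-1}$ is nonnegative on effective cycles, since the Hodge bundle is nef \cite{FL}. It is nonzero on the closure of the hyperelliptic locus and vanishes on the boundary \cite{Faber,Looijenga}. Hence our cycle is nonzero on $\M_g$.

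For (4), the class of $\M_{2d}^d$ is a nonzero multiple of $(3d^2+3d+5)\kappa_1^2-24d(d+5)\kappa_2$ \cite{FP,Tarasca}. Writing $\kappa_1=12\lambda$, we get $\kappa_2=\frac{57}{5}\lambda^2$ on $\M_{10}\smallsetminus\M_{10}^5$. We combine this with four Faber--Zagier relations. Put
\[
\alpha=\log\sum_{i\geq 0}\frac{(6i)!}{(3i)!\,(2i)!}\Big(\frac t{72}\Big)^i=\frac56t+5t^2+\frac{1105}{18}t^3+1130t^4+\frac{82825}3t^5+\cdots
\]
and $\beta=-1+2t+12t^2\alpha'$. For $f=\sum f_it^i$, write $\{f\}=\sum f_i\kappa_it^i$, where $\kappa_0=18$. Let $E=\exp(-\{\alpha\})$. By \cite{PP}, applied to the partitions $(1)$, $\emptyset$, $(4)$, and $(1,1)$, the classes
\[
R_1=[E\{\beta\}]_{t^4},\quad R_2=[E]_{t^5},\quad R_3=[E\{t\beta\}]_{t^5},\quad R_4=[E(\{\beta\}^2+\{\beta^2\})]_{t^5}
\]
vanish on $\M_{10}$. Substituting for $\kappa_1$ and $\kappa_2$ gives
\[
\begin{pmatrix}\lambda R_1\\ \frac{18}5R_2\\ R_3\\ \frac14(R_4-342R_2)\end{pmatrix}
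=\begin{pmatrix}23441&-41170&2255&0\\-27282&4641&4068&-9939\\18902&-26509&1236&221\\-231784&-248017&49266&-51247\end{pmatrix}
\begin{pmatrix}\lambda^5\\ \lambda^2\kappa_3/3\\10\lambda\kappa_4\\10\kappa_5\end{pmatrix}.
\]
Modulo $13$, the rows are $(2,1,6,0)$, $(5,0,-1,6)$, $(0,-2,1,0)$, and $(6,-3,9,-1)$, which are linearly independent. So the matrix is invertible and $\lambda^5=0$.
\end{proof}

\section{Curves on rational surfaces}

Let $\B_k$ be the smooth projective variety of sequences of $k$ point blowups $Y\to\pp^2$, with infinitely near points allowed. Write $h$ for the class of a line and $e_1,\dots,e_k$ for the total transforms of the exceptional curves. The universal surface over $\B_k$ is $\B_{k+1}$. By the blowup formula, its pullback to an admissible or Tate base is again admissible or Tate. In particular, $\B_k$ is Tate.

\subsection{Anticanonical curves}
Let $\Z_k$ be the space of pairs $(Y,D)$ with $Y\in\B_k$ and $D\in|-K_Y|$. Then $\Z_0$ is the space of plane cubics, and $\Z_{k+1}$ is the universal divisor $D$ over $\Z_k$.

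\begin{lem}\label{anticanonical}
The space $\Z_k$ is admissible, and so is every fiber product of copies of $D$ and $Y$ over it.
\end{lem}

\begin{proof}
The $b$-fold fiber power of $D$ is the image of $\Z_{k+b}$ under a proper map, so it is enough to treat $\Z_k$. Over the smooth cubics, $\Z_k$ is the $k$-fold fiber power of the cubic, which is admissible by Theorem~\ref{inputs}(1).

The singular cubics form finitely many orbits under $\PGL_3$, so we may fix one of them. At each step, the center of the blowup lies on the reduced total transform of this cubic, a curve whose components are rational. Record whether the center is a singular point of that curve, and which one, or a smooth point, and on which component. These discrete choices determine the components and singular points of the next total transform, and the multiplicities of the components in the next anticanonical divisor. They define a stratification. In each stratum, a center is either determined by the earlier ones or varies in the complement of finitely many sections of a $\pp^1$-bundle. So each stratum is Tate.
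\end{proof}

\subsection{Plane models}
Let $C$ be a smooth irreducible curve on a smooth rational surface $Y$, and let $\Delta=p_1+\dots+p_n$ be a reduced divisor on $C$. The sequence $0\to\cO_Y\to I_\Delta(C)\to\cO_C(C-\Delta)\to 0$ and Serre duality give
\begin{equation}\label{indep}
H^1(Y,I_\Delta(C))\cong H^0(C,\cO_C(\Delta+K_Y))^\vee .
\end{equation}
In particular, this group vanishes if $n<-K_Y\cdot C$.

Let $\V_{g,d}$ be the stack of smooth genus $g$ curves with a base point free $g^2_d$ that is birational onto its image. Let $m=(m_1\geq\dots\geq m_k\geq 2)$ be the sequence of multiplicities of the singular points of the image, including infinitely near ones. Write $\V(m)\subset\V_{g,d}$ for the locus with sequence $m$, and put $s(m)=3d-\sum m_i$. The genus formula gives
\begin{equation}\label{sbound}
s(m)=2g-2+d(6-d)+\sum_i m_i(m_i-2).
\end{equation}
Blowing up the singular points embeds $C$ in a surface $Y$ with $-K_Y\cdot C=s(m)$.

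\begin{prop}\label{plane}
The loci $\V(m)$ form a stratification of $\V_{g,d}$, and the condition $m_1\geq 3$ is closed. Let $\V(m)_n$ be the stack of curves in $\V(m)$ with $n$ distinct marked points.
\begin{enumerate}
\item The open locus in $\V(m)_n$ where \eqref{indep} vanishes is Tate. In particular, $\V(m)_n$ is Tate for $n<s(m)$.
\item Suppose $(d;m)$ is $(5;2,2)$ or $(8;3,2^9)$, and let $s=s(m)$. The locus in $\V(m)_n$ where $p_1+\dots+p_s\sim-K_Y|_C$ is admissible for $n=s$ and for $n=s+1$. In particular, $\V(m)_s$ is admissible.
\end{enumerate}
\end{prop}

\begin{proof}
Choose coordinates on $\pp^2$. Consider the pairs consisting of a curve in $\V_{g,d}$ and a surface $Y\in\B_k$ such that the total transform of the image, minus $\sum m_ie_i$, is effective. This space of pairs is proper over $\V_{g,d}$, and its image contains $\V(m)$. For such a pair, let $m_i'$ be the actual multiplicity at the $i$th center. Then $\sum(m_i'-m_i)e_i$ is effective, so its first nonzero coefficient is positive. If there is such a coefficient, the multiplicity sequence of the curve is lexicographically greater than $m$. If there is none, the genus formula shows that the strict transform is smooth and the sequence is $m$.

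Hence the multiplicity sequence is upper semicontinuous in the lexicographic order, which proves the first assertion. Moreover, $\V(m)$ is the image under a proper map of the stack of pairs $(Y,C)$, taken modulo $\PGL_3$, where $C$ is a smooth irreducible curve of class $\Gamma=dh-\sum m_ie_i$. So we may work with these pairs.

The locus in (1) is open in a projective bundle over the open subset of the $n$-fold fiber power of $Y$ where the points are distinct and $H^1(I_\Delta(\Gamma))=0$. It is therefore Tate.

In (2), the class $2K_Y+\Gamma$ is $-h$ or $2h-e_1$. In both cases its $H^1$ vanishes. By Serre duality, $H^0(Y,-K_Y)\to H^0(C,-K_Y|_C)$ is surjective. So our locus is the proper image of the space where we also choose $D\in|-K_Y|$ with $D\cap C=p_1+\dots+p_s$. There, $p_s$ is determined by the other data. The group \eqref{indep} vanishes for the remaining $n-1$ points. For $n=s$ this holds by degree, and for $n=s+1$ it holds because $p_{s+1}\not\sim p_s$. Thus our space is open in a projective bundle over an open subset of the fiber product of $s-1$ copies of $D$ and $n-s$ copies of $Y$ over $\Z_k$. Now apply Lemma~\ref{anticanonical}.
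\end{proof}

\section{Genus 3 with at most 19 marked points}

Let $\mathcal Q$ be the moduli stack of normal quartic surfaces in $\pp^3$ that are not cones. Let $\mathcal S^n\to\mathcal Q$ be the $n$-fold fiber power of the universal surface. We first prove the following, and then deduce Theorem~\ref{g3}.

\begin{prop}\label{surfaces}
The stack $\mathcal S^n$ is admissible for every $n$.
\end{prop}

It is the combination of Lemmas~\ref{K3} and \ref{irrational} below.

\subsection{The K3 locus}

\begin{lem}\label{K3}
The part of $\mathcal S^n$ over the surfaces with at worst Du Val singularities is admissible.
\end{lem}

\begin{proof}
The primitive cohomology lattice of a smooth quartic is the sum of a lattice of rank one and an even unimodular lattice of signature $(2,18)$. After a change of sign, it spans a quadratic space $V$ as in Theorem~\ref{inputs}(3). Choose a neat level. Let $T$ be the normalization of the Du Val locus in the corresponding level cover of the locus of smooth quartics. By the Torelli theorem and simultaneous resolution, the period map identifies $T$ with an open subset of a Shimura variety for $\SO(V)$. The second cohomology of the smooth fibers extends to a local system $\mathbb H$ on $T$, whose stalks are the second cohomology groups of the minimal resolutions. Up to Tate twist, $\mathbb H$ is attached to the representation $\mathbf 1\oplus V$. These identifications are defined over a number field; see \cite[Chapter 6]{Huybrechts} and \cite{MP}.

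Let $f$ be the family of quartics over $T$. The sheaves $R^jf_*\qb_\ell$ are constant for $j=0,4$ and vanish for $j=1,3$. For $j=2$ we get a subsheaf of $\mathbb H$, since the cohomology of a Du Val surface injects into that of its resolution. By the Leray spectral sequence, the pure homology of a fiber power of $f$ is built from subquotients of Tate twists of the groups $P_i(T,(R^2f_*\qb_\ell)^{\otimes j})$. These are quotients of $P_i(T,\mathbb H^{\otimes j})$, which is admissible by \eqref{IH} and Theorem~\ref{inputs}(3).
\end{proof}

\subsection{Del Pezzo surfaces}
Normal Gorenstein del Pezzo surfaces of degrees $2$ and $1$ are the normal hypersurfaces
\[
u^2=R(x,y,z)\ \text{ in }\pp(1,1,1,2),\qquad u^2=\zeta^3+A_2\zeta^2+A_4\zeta+A_6\ \text{ in }\pp(1,1,2,3).
\]
Here $R$ is a quartic form and $A_j$ is a form of degree $j$ in $x,y$. Let $\mathcal D$ be the stack of pairs $(\Sigma,D)$, where $\Sigma$ is such a surface and $D\in|-K_\Sigma|$. If we require $D=\{x=0\}$, then the space of equations of either kind is a torsor over the corresponding part of $\mathcal D$ under a connected group.

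\begin{lem}\label{delpezzo}
Every fiber product of copies of $\Sigma$ and $D$ over $\mathcal D$ is admissible.
\end{lem}

\begin{proof}
Either $\Sigma$ has Du Val singularities, or it is the cone over a genus one curve $E$ with a line bundle $N$ of degree $1$ or $2$ \cite{HW}. A cone is the image of a $\pp^1$-bundle over $E$. On it, either $D$ is a copy of $E$ that varies in an affine space, or $D$ is the union of the rulings over a divisor in $|N|$. In the second case we order the points of that divisor, which amounts to choosing at most one point of $E$. Both cases then follow from Theorem~\ref{inputs}(1).

For the Du Val surfaces of degree $9-k$, let $\B_k^\circ\subset\B_k$ be the open set of weak del Pezzo surfaces. We recall why taking anticanonical models gives a finite surjective map from $\B_k^\circ/\PGL_3$ to the stack of Du Val del Pezzo surfaces. Let $Y\to\Sigma$ be the minimal resolution, and let $W'\subset W(E_k)$ be the Weyl group generated by its $(-2)$-curves. The deformation space of $Y$ is a $W'$-cover of that of $\Sigma$ \cite{BW}. Normalize the stack of Du Val surfaces in the $W(E_k)$-cover of markings of the smooth surfaces. Near $\Sigma$, this normalization consists of one copy of the deformation space of $Y$ for each $W'$-orbit of markings of $\Pic Y$. Each orbit contains exactly one marking that comes from a sequence of blowups, namely the one that makes the $(-2)$-curves positive roots; see \cite{Demazure}. So the normalization is $\B_k^\circ/\PGL_3$.

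It follows that the Du Val part of our fiber product is the proper image of an open subset of a space in Lemma~\ref{anticanonical}, taken modulo $\PGL_3$.
\end{proof}

\subsection{The remaining quartics}
The four types of equations in the next proof go back to Noether \cite{Noether}.

\begin{lem}\label{irrational}
The part of $\mathcal S^n$ over the surfaces with a singularity that is not Du Val is admissible.
\end{lem}

\begin{proof}
Choosing such a singular point $o\in S$ is a proper surjective base change. Put $o=(0:0:0:1)$, and write the equation of $S$ as
\[
w^2f_2+2wf_3+f_4=0,
\]
where $f_j$ is a form of degree $j$ in $x,y,z$. If $f_2$ has rank at least two, the singularity has type $A$. So either $f_2=0$ or we may take $f_2=x^2$. In the latter case, setting $w=1$ and completing the square puts the singularity in the form $x^2+\phi(y,z)$, where the cubic part of $\phi$ is $2f_3(0,y,z)$. As the singularity is not simple, this cubic is zero or a cube, say $2\beta y^3$. If $\beta\neq 0$, the coefficients of $z^4$, $yz^3$, and $z^5$ in $\phi$ must also vanish. In that case write
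\[
f_3=\alpha xz^2+xzB_1+B_3,\qquad f_4=C_0z^4+C_1z^3+C_2z^2+C_3z+C_4,
\]
with $B_j,C_j$ forms of degree $j$ in $x,y$ and $B_3(0,1)=\beta$. The three coefficients are
\[
C_0-\alpha^2,\qquad (C_1-2\alpha B_1)(0,1),\qquad -\alpha(C_1-2\alpha B_1)(1,0).
\]
We obtain four strata:
\begin{enumerate}
\item[(I)] $f_2=0$;
\item[(II)] $f_2=x^2$ and $f_3=xq$;
\item[(III)] $f_2=x^2$, $\beta\neq0$, $\alpha=C_0=0$, and $C_1=\gamma x$;
\item[(IV)] $f_2=x^2$, $\alpha\beta\neq0$, $C_0=\alpha^2$, and $C_1=2\alpha B_1$.
\end{enumerate}
Each is the quotient of an open set of equations of the given shape by a linear algebraic group. So it suffices to treat the fiber powers over these spaces of equations.

\smallskip\noindent\emph{Type} (I). The forms $f_3$ and $f_4$ are coprime. The surface is the union of $o$, a copy of $\pp^2\smallsetminus V(f_3)$, and an affine line over each point of $V(f_3,f_4)$. Stratify the fiber power by the pieces in which the marked points lie. This reduces us to the spaces $T_b$, for $b\leq12$, of pairs $(f_3,f_4)$ with $b$ distinct common zeros. The space $T_{12}$ is open in $T_{11}$. For $b\leq 11$, the points impose independent conditions on quartics, by the Cayley--Bacharach theorem. So, up to scaling $f_3$, the space $T_b$ is open in a vector bundle over an open subset of $\Z_b$. Lemma~\ref{anticanonical} applies.

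\smallskip\noindent\emph{Type} (II). Put $u=wx+q$. This identifies $S\smallsetminus\{x=0\}$ with $\Sigma\smallsetminus D$, where $\Sigma$ is given by $u^2=R:=q^2-f_4$. The surface $\Sigma$ is normal, since otherwise $x^2$ would divide $R$ and $S$ would be singular along $x=q=0$. The rest of $S$ consists of $o$ and an affine line for each point of $D\cap\{u=q\}$. There are at most four such points, and they have distinct images on the line $x=0$.

We are reduced to the spaces of pairs $(R,q)$ with some points on $\Sigma$ and $b\leq4$ distinct points on $D\cap\{u=q\}$. The space with $b=4$ is open in the one with $b=3$. For $b\leq3$, the points impose independent affine linear conditions on $q$. Forgetting $q$ and applying Lemma~\ref{delpezzo} finishes this case.

\smallskip\noindent\emph{Type} (III). We have $\gamma\neq0$, since otherwise $S$ is singular along $x=y=0$. Scale so that $\gamma=-1$. The curve $S\cap\{x=0\}$ is the union of the line $x=y=0$ and an affine line. Putting $\zeta=xz$ and $u=wx^2+f_3$ identifies its complement with $\Sigma\smallsetminus D$, where $\Sigma$ has degree one and
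\[
A_2=B_1^2-C_2,\qquad A_4=2B_1B_3-xC_3,\qquad A_6=B_3^2-x^2C_4 .
\]
The surface $\Sigma$ is normal, because $\Sigma\smallsetminus D$ is normal and $D$ is reduced. The space of all equations of this shape is an affine bundle over the space of tuples $(A_2,A_4,A_6,\beta)$ with $\beta^2=A_6(0,1)\neq 0$. Such a tuple gives $(\Sigma,D)$ together with the point $(x,y,\zeta,u)=(0,1,0,\beta)$ of $D$. The tuples with $\Sigma$ normal form a torsor under a connected group over an open subset of the universal divisor $D$. Again Lemma~\ref{delpezzo} applies.

\smallskip\noindent\emph{Type} (IV). Scale so that $\alpha=\beta=1$. The curve $S\cap\{x=0\}$ is the union of $o$ and an affine line. On the chart $x=1$, put $t=y$ and $u=w+f_3$. The equation becomes
\[
u^2=az^2+bz+c,\qquad a=B_1^2+2B_3-C_2,\quad b=2B_1B_3-C_3,\quad c=B_3^2-C_4 .
\]
The polynomials $a,b,c$ in $t$ are subject only to $a=2t^3+\cdots$, $\deg b\leq4$, and $c=t^6+\cdots$. So $\delta=b^2-4ac$ has leading term $-8t^9$. Translating $z$, we may reduce $b$ modulo $a$. Up to affine bundles, the base is then the space $T$ of triples $(a,\delta,b\bmod a)$ with $b^2\equiv\delta\pmod a$.

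Stratify $T$ by the multiplicities and coincidences of the roots of $a$ and $\delta$. Over a stratum, form a finite cover $T'$ as follows. Label the distinct roots $e_j$ of $a$ and $t_i$ of $\delta$. Choose square roots of all $e_j-e_k$ and $t_i-e_j$. For each common root $e$ of $a$ and $\delta$, choose a square root $v$ of $c(e)$. Over $T'$, the polynomial $az^2+bz+c$ has a specified square root at each $t=t_i$. So each degenerate fiber of the conic bundle is the image of two copies of $\mathbb A^1$. The rest of the conic bundle is open in a $\pp^1$-bundle over an open subset of the $t$-line. It therefore suffices to show that $T'$ is admissible.

Let $U$ be the space of labeled roots with the chosen square roots of differences. Each $t_i$ that is not a root of $a$ gives a point of the curve defined by the equations $r_j^2=t-e_j$. If $a$ has at most two distinct roots, this curve is rational and the $e_j$ have no moduli, so $U$ is Tate. If $a$ has three roots, the curve is open in the multiplication-by-two cover of the elliptic curve $r^2=a(t)$. The square roots of the $e_j-e_k$ are then defined on the modular curve of level $4$. So $U$ is admissible by Theorem~\ref{inputs}(1).

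Finally, the fiber of $T'\to U$ is a product over the roots $e$ of $a$. Let $m\leq3$ and $\mu$ be the multiplicities of $e$ in $a$ and $\delta$, and put $s=t-e$. Over $U$, both $a/s^m$ and $\delta/s^\mu$ have invertible square roots as power series in $s$. If $\mu=0$, the factor at $e$ consists of two points. If $\mu>0$, rescaling $b$ and $v$ identifies it with the fixed variety
\[
\{(b\bmod s^m,\ v)\ :\ b\equiv 0\bmod s,\ \ b^2-v^2s^m\equiv s^\mu\bmod s^{m+1}\}.
\]
For $m=1$ this is finite. For $m=2$ it is empty or an affine conic, and for $m=3$ it is a union of affine lines. Hence $T'$ is the product of $U$ with a Tate variety.
\end{proof}

\subsection{Plane sections}

\begin{proof}[Proof of Theorem~\ref{g3}]
Let $X\subset\M_{3,n}$ be the nonhyperelliptic locus. It is Tate for $n\leq11$, by Proposition~\ref{plane}(1), so assume $12\leq n\leq19$. Let $\mathcal R\subset\mathcal S^n$ be the locally closed substack where the marked points are distinct and lie on a smooth plane section $C$ of $S$. The points are not collinear, so $C$ is unique, and we get a map $\pi\colon\mathcal R\to X$.

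We compute the fiber over a pointed curve $C=V(f)$ in the plane $w=0$. The quartics with this plane section have equations
\[
F=f+wf_3+w^2f_2+w^3f_1+w^4f_0,
\]
where $f_j$ is a ternary form of degree $j$. They are all normal, since they are smooth along $C$. The group fixing the plane pointwise is $\mathbb G_a^3\rtimes\mathbb G_m$. The first factor translates $f_3$ freely by the span of the partial derivatives of $f$. The quotient by this factor is an affine space of dimension $7+6+3+1=17$, whose origin corresponds to the cones. Hence $\pi$ is smooth and proper, and its fibers are weighted projective stacks
\[
\pp(1^7,2^6,3^3,4)
\]
of dimension $16$. This is an instance of Pinkham's description of the negative weight deformations of a cone \cite{Pinkham}.

Let $\mathcal H$ be the line bundle with fiber $H^0(S,\omega_S)$, and let $\eta=c_1(\mathcal H)$. The residue of the standard form with denominator $F$ generates this fiber, and it has weight one under scaling $w$. So $\mathcal H$ restricts to $\cO(\pm1)$ on the fibers of $\pi$, and $\pi_*\eta^{16}\neq0$.

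Choose a smooth open substack $U\subset\mathcal S^n$ in which $\mathcal R$ is closed, and let $j\colon\mathcal R\to U$ be the inclusion. Since $\mathcal R$ is smooth over $\mathcal Q$, its normal bundle can be computed with $S$ fixed. It is
\[
N=\operatorname{coker}\Big(H^0(C,N_{C/S})\to\bigoplus_{i=1}^nN_{C/S}|_{p_i}\Big),
\]
of rank $n-3$. By adjunction, $N_{C/S}=\omega_C\otimes\mathcal H^{-1}$. So $N$ is the tensor product of $\mathcal H^{-1}$ with a bundle pulled back from $X$. For any $\xi\in P_k(X)$, the self-intersection and projection formulas give
\[
\pi_*j^*j_*\big(\eta^{19-n}\,\pi^*\xi\big)=\pi_*\big(c_{n-3}(N)\,\eta^{19-n}\big)\,\xi=(-1)^{n-3}\pi_*(\eta^{16})\,\xi .
\]
Hence $P_k(X)$ is a Tate twist of a direct summand of the pure homology of $U$. The latter is admissible by Proposition~\ref{surfaces}.
\end{proof}

\section{Genus 4 with at most 13 marked points}

In this section we prove Theorem~\ref{g4}. The hyperelliptic locus is covered by Lemma~\ref{lowgon} below, so we consider nonhyperelliptic curves.

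The series $|K_C-p_n|$ maps $C$ birationally to a plane quintic with $m=(2,2)$. Here $s(m)=11$ and $-K_Y|_C=2K_C-p_n$. Proposition~\ref{plane}, applied to the other marked points, proves the theorem for $1\leq n\leq12$. The case $n=0$ follows from the case $n=1$.

Let $n=13$ and $\Delta=p_1+\dots+p_{13}$. The locus where $h^0(\Delta-2K_C)=0$ is Tate, by Proposition~\ref{plane}(1). On its complement, $\Delta\sim2K_C+p$ for a unique point $p$. The locus where $p$ is a marked point is admissible by Proposition~\ref{plane}(2), after relabeling so that we project from a different marked point.

It remains to treat the locus where $p$ is not marked. Choosing a $g^1_3$ gives a finite cover $\Phi$ of this locus. The choice embeds $C$ in a ruled surface $Y\to\pp^1$, isomorphic to $\mathbb F_0$ or $\mathbb F_2$. Write $A$ for the class of a fiber and $H=-K_Y/2$. Then $C\in|3H|$ and $H|_C=K_C$.

\subsection{An auxiliary curve of genus 2}
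Let $\Psi$ be the stack of tuples $(Y,G,p_1,\dots,p_{13})$ of the following kind. The ruled surface $Y$ is as above, $G\in|2H+A|$, the $p_i$ are distinct smooth points of $G$ that do not lie on a $(-2)$-curve, and
\begin{equation}\label{psi}
\cO_G(\Delta)\cong\cO_G(3H-A).
\end{equation}
The curve $G$ has arithmetic genus $2$, and the sections of $\omega_G=\cO_G(A)$ are cut out by the fibers. The class $3H-A$ is negative on the $(-2)$-curve of $\mathbb F_2$ and positive on every other curve. So \eqref{psi} forces every component of $G$ to contain a marked point. In particular, $G$ is reduced.

\begin{lem}
The stack $\Phi$ is open in a $\pp^3$-bundle over $\Psi$.
\end{lem}

\begin{proof}
Take a point of $\Phi$, let $F$ be the fiber through $p$, and write $F\cap C=p+R$. All cohomology of $\cO_Y(A-H)$ vanishes. So there is a unique $G\in|2H+A|$ with $G\cap C=\Delta+R$. It does not contain $F$, since $p\notin\Delta$. The scheme $F\cap G$ has length two and contains $R$, so it equals $R$. Thus $C|_G-F|_G$ is an effective Cartier divisor on $G$, with length one at each $p_i$ and no other points. Hence $G$ is smooth at the $p_i$ and \eqref{psi} holds.

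Conversely, a point of $\Psi$ gives an exact sequence
\[
0\to\cO_Y(H-A)\to I_\Delta(3H)\to\omega_G\to0 .
\]
Since $h^0(H-A)=2$ and $h^1(H-A)=0$, the curves $C\in|3H|$ through $\Delta$ form a $\pp^3$. A smooth one meets $G$ in $\Delta$ and two points on a fiber. It therefore satisfies $\Delta\sim2K_C+p$, where $p$ is its third point on that fiber. Smoothness and the condition $p\notin\Delta$ are open.
\end{proof}

It now suffices to show that $\Psi$ is admissible.

\begin{lem}
The closed locus in $\Psi$ where $G$ contains a fiber is admissible.
\end{lem}

\begin{proof}
Pass to the finite cover on which a fiber $F\subset G$ is chosen. Then $G=G_0+F$ with $G_0\in|-K_Y|$. Three marked points lie on $F$ and ten lie on $G_0$. Single out marked points $x\in F$ and $y\in G_0$. They lie on different fibers, so $h^0(\cO_G(x+y))=1$ by Riemann--Roch. By \eqref{psi}, they are determined by the other data, as the zeros of the unique section of a line bundle. So our locus is open in the space of $(Y,G_0,F)$ with nine points on $G_0$ and two on $F$.

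Blow up the first point on $G_0$ and contract the fiber through it, to get $\mathbb F_1$. This identifies the space of $(Y,G_0)$ with nine such points with an open subset of $\Z_{10}/\PGL_3$. Adding $F$ and its two points gives a tower of $\pp^1$-bundles. Now apply Lemma~\ref{anticanonical}.
\end{proof}

\subsection{Cube roots and triple covers}
The next proof uses the correspondence between $3$-torsion classes on a double cover and triple covers with the same discriminant. It is a geometric analogue of the correspondence behind the reflection theorems of Scholz and Ohno--Nakagawa \cite{Nakagawa}.

\begin{lem}
The open locus in $\Psi$ where $G\to\pp^1$ is finite is admissible.
\end{lem}

\begin{proof}
Here $\nu\colon G\to\pp^1$ is a double cover branched along a divisor $\delta$ of degree $6$. The surface $Y$ is recovered from $L=\cO_G(H)$ as the projectivization of $\nu_*L$. So our locus is open in the stack $\Psi'$ of tuples $(G\to\pp^1,L,p_1,\dots,p_{13})$, where the $p_i$ are arbitrary points of the smooth locus $G^\circ$ and
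\[
L^3\cong\cO_G(p_1+\dots+p_{13}+A).
\]
Stratify by the multiplicities of $\delta$. On each stratum, $\Gamma=\Pic^0(G)[3]$ is a finite \'etale group scheme. The fiber of $\Psi'$ over $G$ is a $\Gamma$-torsor over a union of components of $(G^\circ)^{13}$.

Suppose first that $G$ is reducible. There are three such double covers up to isomorphism, and each component of $G^\circ$ is $\pp^1$ minus at most three points. The maximal abelian cover of exponent $3$ of such a component is open in $\pp^1$ or in the Fermat cubic. Products of these curves map finitely onto the components of the fiber of $\Psi'$, which is therefore admissible.

Now suppose that $G$ is irreducible, and put
\[
\mathcal T=\{(p,M)\in G^\circ\times\Pic^1(G): M^3\cong\cO_G(p+A)\}.
\]
This is a $\Gamma$-torsor over $G^\circ$. It is connected, being the pullback of an isogeny along the Abel map \cite[Chapter VI]{Serre}. Setting $L=M_1\otimes\dots\otimes M_{13}(-4A)$ identifies the fiber of $\Psi'$ with the quotient of $\mathcal T^{13}$ by the kernel of the sum map $\Gamma^{13}\to\Gamma$. So its compactly supported cohomology is
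\begin{equation}\label{characters}
\bigoplus_{\chi\in\widehat\Gamma}\big(H_c^*(\mathcal T)_\chi\big)^{\otimes13}.
\end{equation}
The hyperelliptic involution $\sigma$ acts on $\mathcal T$ and acts on $\Gamma$ by $-1$. Put $E_\chi^\circ=G^\circ$ for $\chi=1$, and $E_\chi^\circ=(\mathcal T/\ker\chi)/\sigma$ otherwise. Since $\sigma$ exchanges the eigenspaces of $\chi$ and $\chi^{-1}$, the group $H_c^*(\mathcal T)_\chi$ is a summand of $H_c^*(E_\chi^\circ)$.

These constructions are canonical, and apply equally to the direct images over a stratum. Let $\mathcal X$ be the finite \'etale cover of the stratum that parametrizes pairs $(G,\chi)$, and let $E$ be the smooth completion of $E_\chi^\circ$. By \eqref{characters}, it is enough to show that the $13$-fold fiber power of $E$ over $\mathcal X$ is admissible.

The cover $E\to\pp^1$ is connected, of degree $2$ if $\chi=1$ and of degree $3$ otherwise. Its local monodromy is a transposition exactly at the points of odd multiplicity in $\delta$, and is trivial away from $\delta$. So $\delta$ is the branch divisor of $E$ plus $2\epsilon$, for an effective divisor $\epsilon$. The pair $(E\to\pp^1,\epsilon)$ determines $G$. As $\mathcal T$ is connected, it also determines $\ker\chi$, and hence $(G,\chi)$ up to $\sigma$. Fix the ramification type of $E$, the multiplicities of $\epsilon$, and the coincidences between $\epsilon$ and the branch points. The resulting stacks of pairs $(E\to\pp^1,\epsilon)$ are proper and \'etale over the space of divisors $\delta$ of the given type, as is $\mathcal X$. Thus $\mathcal X$ is identified with a union of their components, up to finite stabilizers. After labeling the special points, there are four cases.
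\begin{itemize}
\item $E$ has genus $2$. Then $E=G$ and the base is $\M_2\subset\A_2$. Apply \eqref{IH} and Theorem~\ref{inputs}(2), noting that $6+13\leq22$.
\item $E$ has genus $1$ and degree $2$. Then $\epsilon$ is one point, which either moves freely or is a branch point. Apply Theorem~\ref{inputs}(1).
\item $E$ has genus $1$ and degree $3$. Then $\epsilon=0$, and there are at most two points $x_j$ of total ramification. The map is a pencil in a complete $g^2_3$ that contains the divisors $3x_j$, and any difference of the $x_j$ is $3$-torsion. So the base is open in a projective bundle over a modular curve. Apply Theorem~\ref{inputs}(1).
\item $E$ has genus $0$. The base is open in a space of pencils of binary quadrics or cubics that contain at most two prescribed forms with a repeated root, together with freely moving points of $\pp^1$, taken modulo $\PGL_2$. This is Tate, and the fiber power of $E$ is a tower of $\pp^1$-bundles.\qedhere
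\end{itemize}
\end{proof}

This completes the proof of Theorem~\ref{g4}.

\section{Special loci in higher genus}

Here we show that the loci to which we will apply Lemma~\ref{lefschetz} are admissible with enough marked points.

\subsection{Hyperelliptic, trigonal, and bielliptic loci}
The first two statements below also follow from the results on Chow rings in \cite{CaLa}.

\begin{lem}\label{lowgon}
Let $g\geq4$. The locus $\M_g^2$ is $(2g+5)$-admissible, the locus $\M_g^3$ is $(g+7)$-admissible, and the bielliptic locus is $(2g-3)$-admissible.
\end{lem}

\begin{proof}
A double or triple cover of $\pp^1$ embeds canonically in one of finitely many Hirzebruch surfaces $Y$, with $-K_Y\cdot C$ equal to $2g+6$ or $g+8$, respectively. Stratify by $Y$. By \eqref{indep}, the space of pointed curves on $Y$ is open in a projective bundle over an open subset of $Y^n$. Now divide by the automorphisms of $Y$.

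A bielliptic curve has an equation $y^2=f$, where $f\in H^0(E,N^2)$ and $\deg N=g-1$. Stratify by the coincidences among the images $x_i\in E$ of the marked points. Conjugate points determine each other, so we may assume that the $x_i$ are distinct. For $n<2g-2$, the conditions $f(x_i)=y_i^2$ are independent. So the stratum is open in an affine bundle over a vector bundle over the space of $(E,N,x_1,\dots,x_n)$. Apply Theorem~\ref{inputs}(1).
\end{proof}

\subsection{Tetragonal and pentagonal loci}

\begin{lem}\label{covers}
Let $g\geq4$. The locus $\M_g^4$ is $3$-admissible, and $\M_g^5$ is $1$-admissible.
\end{lem}

\begin{proof}
The stack of degree $d$ covers of $\pp^1$ is proper over $\M_g\smallsetminus\M_g^{d-1}$, so it suffices to treat pointed covers. We use the structure theorems of Casnati and Ekedahl \cite{CE,Casnati}. They associate vector bundles $\mathcal E$ and $\mathcal F$ on $\pp^1$ to a cover, of ranks $3$ and $2$ if $d=4$, and of ranks $4$ and $5$ if $d=5$. Stratify by the splitting types. Each stratum is the quotient by a linear algebraic group of an open set of sections $\theta$ of
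\[
\Sym^2\mathcal E\otimes\mathcal F^\vee\quad(d=4),\qquad \mathcal E\otimes\det\mathcal E^{\vee}\otimes\textstyle\bigwedge^2\mathcal F\quad(d=5).
\]
The curve is the locus in $\pp\mathcal E$ where $\theta$ vanishes, or where it has rank at most two, respectively. Let $G$ be the connected group of automorphisms of $(\pp^1,\mathcal E,\mathcal F)$.

Let $d=5$. Along with a marked point $p$ over $t\in\pp^1$, choose a plane $W\subset\mathcal F_t$ such that $\theta(p)\in\bigwedge^2W$. This is a proper surjective cover, and for fixed $(p,W)$ the condition on $\theta$ is linear. The stabilizer of $t$ in $G$ acts through a group containing Borel subgroups of $\GL(\mathcal E_t)$ and $\GL(\mathcal F_t)$. So $G$ has finitely many orbits of pairs $(p,W)$, and Lemma~\ref{formal}(5) applies.

Let $d=4$. A splitting of $\mathcal E$ makes $\pp\mathcal E$ a toric threefold, with torus $T$. We claim that $G$ has finitely many orbits on $(\pp\mathcal E)^2$, each containing a pair fixed by a subtorus $T'\subset T$ of dimension two. If the points lie in different fibers, move these fibers to $0$ and $\infty$. A map between summands of different degrees can be prescribed independently at $0$ and $\infty$. So we can move each point into a summand of the form $\cO(e)^{\oplus r}$, and then move both to coordinate points. If both points lie over $0$, a Borel subgroup of $\GL_3$ moves them to $([v_i],[v_j])$ or $([v_i],[v_i+v_j])$, where the $v_i$ are the coordinate vectors. This proves the claim, and settles the case of at most two marked points.

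For three points, we may fix $(p_1,p_2)$ as in the claim. Stratify $\pp\mathcal E$ by $T$-orbits, and by the number of conditions that $p_3$ imposes on the sections vanishing at $p_1$ and $p_2$. The strata are $T'$-invariant. So each is either open in a $T$-orbit or a finite union of $T'$-orbits, and hence is Tate. Over each stratum, the choices of $\theta$ form an open subset of a vector bundle.
\end{proof}

\subsection{Genus 5}
For the Chow ring with at most nine marked points, see \cite{CaLa,Liu}.

\begin{lem}\label{g5}
The moduli space $\M_5$ is $11$-admissible.
\end{lem}

\begin{proof}
By Lemma~\ref{lowgon}, we may assume that $C$ has gonality $4$. It is then an intersection of three quadrics in $\pp^4$. The conditions imposed on quadrics by the marked points have corank $h^0(\Delta-K_C)$, which is at most one since $\deg(\Delta-K_C)\leq3$. For fixed corank, the nets of quadrics through the points form a Grassmann bundle. So it suffices to show that the corank one locus in $(\pp^4)^n$ is Tate.

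Stratify that locus by the set $I$ of points that appear in the unique relation. A stratum is open in the product of $(\pp^4)^{n-|I|}$ with the quotient of
\[
\Big\{(v_i)_{i\in I}\ :\ v_i\in\qb^5\smallsetminus\{0\},\ \ \sum v_i^2=0\ \text{in}\ \Sym^2\qb^5\Big\}
\]
by scalars and sign changes. The displayed variety is open in the space of linear maps $(\qb^5)^\vee\to\qb^I$ with isotropic image. There are finitely many orbits of $\GL_5\times\SO_{|I|}$ on that space, so it is Tate.
\end{proof}

\subsection{Genus 6 through 9}

\begin{lem}\label{g6to9}
The space $\M_6$ is $9$-admissible, $\M_7$ is $4$-admissible, and $\M_8$ is $1$-admissible. For $g=7$, $8$, and $9$, there is a $(21-2g)$-admissible closed subset of $\M_g$ that contains a nonempty divisor.
\end{lem}

\begin{proof}
Let $6\leq g\leq9$. Let $Z_d\subset\M_g$ be the union of $\M_g^3$, the bielliptic locus, and the locus of curves with a $g^2_d$. It is closed. For $d\leq7$, every $g^2_d$ on a curve outside $Z_{d-1}$ is base point free. It is also birational, since otherwise it would give a double or triple cover of a conic, or a double cover of a cubic. So over $\M_g\smallsetminus Z_{d-1}$, the stack $\V_{g,d}$ is proper, with image $Z_d\smallsetminus Z_{d-1}$. By Lemma~\ref{lowgon}, Proposition~\ref{plane}(1), and \eqref{sbound},
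\[
Z_6\text{ is $(2g-3)$-admissible}\qquad\text{and}\qquad Z_7\text{ is $(2g-10)$-admissible}.
\]
Brill--Noether theory gives $Z_6=\M_6$ in genus $6$ and $Z_7=\M_7$ in genus $7$. In genus $8$, the locus $Z_7$ contains the Brill--Noether divisor of curves with a $g^2_7$. Also $\M_8=\M_8^5$, which is $1$-admissible by Lemma~\ref{covers}. It remains to find the divisors in genus $7$ and $9$.

In genus $7$, consider the closed locus in $\V_{7,7}$ where $m_1\geq3$. There $s(m)\geq8$, by \eqref{sbound}. So the union of its image with $Z_6$ is closed and $7$-admissible. We check that this union contains the divisor $\M_7^4$. Let $A$ be a $g^1_4$ on a curve outside $Z_6$. By Riemann--Roch, $K_C-2A$ is equivalent to an effective divisor; let $p$ be one of its points. Then $K_C-A-p$ is a $g^2_7$ that contains $A$ plus three fixed points. So the associated septic has a triple point.

In genus $9$, we take $Z_7\cup\M_9^5$, which contains the divisor $\M_9^5$. The subset $Z_7\cup\M_9^4$ is $3$-admissible by Lemma~\ref{covers}, so we work over its complement. Consider triples $(C,A,R)$, where $A$ is a $g^1_5$ and $R$ is an effective divisor of degree $3$ with $h^0(A+R)\geq3$. Their moduli stack is proper over $\M_9$. It surjects onto the pentagonal locus, because such divisors $R$ are the trisecants of the $g^4_{11}$ given by $K_C-A$, and the virtual number of these is $21\neq0$ \cite[Chapter VIII]{ACGH}. Outside $Z_7\cup\M_9^4$, the series $|A+R|$ is a base point free $g^2_8$. Its degree onto its image divides both $8$ and $5$, so it is birational, and the image has a triple point. Conversely, every plane model with $m_1\geq3$ of such a curve arises in this way.

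So it is enough to treat the strata of $\V_{9,8}$ with $m_1\geq3$, with at most three marked points. By \eqref{sbound}, either $s(m)>3$, or $m=(3,2^9)$ and $s(m)=3$. Proposition~\ref{plane} covers both cases.
\end{proof}

\section{Proof of Theorem \ref{main}}

We first assemble the base cases.

\begin{prop}\label{interior}
If $g\geq2$ and $i+n\leq22$, then $P_i(\M_g,\VV^{\otimes n})$ is admissible.
\end{prop}

\begin{proof}
By Lemmas~\ref{lefschetz} and \ref{supports}(1), the group vanishes for $i<2g-1$, and it is supported on $\M_g^2$ for $i=2g-1$. For odd $n$, the local system $\VV^{\otimes n}$ has no homology on $\M_g^2$, because the hyperelliptic involution acts by $-1$. For even $n$, the Torelli theorem shows that its homology on $\M_g$ equals its homology on the image of $\M_g$ in $\A_g$.

\smallskip\noindent\emph{Genus $2$ and $3$.} The Torelli image is open in $\A_g$. So the case of even $n$ follows from \eqref{IH} and Theorem~\ref{inputs}(2). For odd $n$, only the nonhyperelliptic locus in genus $3$ contributes. There $i\geq5$, so $n\leq17$, and Theorem~\ref{g3} applies.

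\smallskip\noindent\emph{Genus $4$.} We may assume $i\geq7$, so $n\leq15$. Theorem~\ref{g4} covers $n\leq13$. For $n=15$ we have $i=7$, so the group is supported on $\M_4^2$ and vanishes. Let $n=14$ and $i\leq8$. The Torelli image is open in the zero divisor $J\subset\A_4$ of the Schottky form \cite{Igusa}. This form is a cusp form, so $\A_4\smallsetminus J$ is smooth of dimension $10$ with affine coarse space. Its Borel--Moore homology with coefficients in a local system thus vanishes in degrees below $10$. Hence $P_i(J,\VV^{\otimes14})\cong P_i(\A_4,\VV^{\otimes14})$, which is admissible by Theorem~\ref{inputs}(2).

\smallskip\noindent\emph{Genus at least $5$.} We may assume $2g-1\leq i\leq22$, so $g\leq11$. If $i=2g-1$, then $n\leq23-2g\leq2g+5$, and Lemma~\ref{lowgon} applies to $\M_g^2$. If $i=2g$, the group is supported on $\M_g^3$, by Lemmas~\ref{lefschetz} and \ref{supports}(2). Then $n\leq22-2g\leq g+7$, and Lemma~\ref{lowgon} applies again.

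This leaves $i\geq2g+1$, so that $g\leq10$ and $n\leq21-2g$. Lemmas~\ref{g5} and \ref{g6to9} cover $g=5$ and $g=6$, as well as $g=7$ with $n\leq4$ and $g=8$ with $n\leq1$. In the other cases with $7\leq g\leq9$, we have $i\leq22-n\leq3g-4$. By Lemmas~\ref{lefschetz} and \ref{supports}(3), the group is then supported on the closed subset given by Lemma~\ref{g6to9}. Finally, if $g=10$, then $n\leq1$ and $i\leq22=\dim\M_{10}-5$. The group is supported on $\M_{10}^5$, by Lemmas~\ref{lefschetz} and \ref{supports}(4), and Lemma~\ref{covers} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The group $P_k(\M_{g,n})$ is admissible for all $k\leq22$. For $g=0$ it is Tate, and for $g=1$ this follows from Theorem~\ref{inputs}(1). For $g\geq2$, it is a quotient of $P_k(\C^n_{\M_g})$, to which Proposition~\ref{interior} applies.

We now use induction on $3g-3+n$ and the exact sequence
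\[
P_k(\Mb_{g,n}\smallsetminus\M_{g,n})\to H_k(\Mb_{g,n})\to P_k(\M_{g,n})\to0 .
\]
The gluing maps present the left term as a quotient of a direct sum of groups of the forms $H_k(\Mb_{g-1,n+2})$ and $H_a(\Mb_{g_1,n_1})\otimes H_b(\Mb_{g_2,n_2})$, with $a+b=k$. By induction, the constituents of each factor are Tate twists of members of \eqref{list}. A nontrivial member occurs only in degree at least $11$. So both factors can contribute nontrivial members only when $a=b=11$, and then the product is a Tate twist of
\[
\sS_{12}\otimes\sS_{12}\cong\Sym^2\sS_{12}\oplus\sL^{11}.
\]
Hence the left term is admissible, and so is $H_k(\Mb_{g,n})$. Proposition~\ref{levelone} completes the induction.
\end{proof}

\end{document}
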